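\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}{Question}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\scal{\mathrm{scal}}
\def\vol{\mathrm{vol}}
\def\dv{\mathrm{div}}
\def\pr{\mathrm{pr}}
\def\euc{\mathrm{euc}}
\def\R{\mathbb{R}}
\def\cS{\mathcal{S}}
\def\cH{\mathcal{H}}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\n{\mathbf{n}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Volume of fill-ins with a lower scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positive lower bound for the volume of a compact manifold in terms of its boundary metric, its boundary mean curvature $H$ and a lower bound for its scalar curvature, provided that $\max H+\min H>0$. This threshold is sharp. The result answers a question of Miao and Gromov for all such boundary data, in every dimension and with no spin or other topological assumption. The estimate is local, and it also yields a reverse isoperimetric inequality for manifolds with strictly mean convex boundary.
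\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Under a Ricci curvature bound, the boundary of a compact manifold controls much of its interior. For instance, if $\Ric\geq0$ and the boundary has positive mean curvature $H$, then the Heintze--Karcher inequality \cite{HK78} bounds the volume from above by a multiple of $\int H^{-1}$. Nothing of this kind holds for scalar curvature, because a manifold of positive scalar curvature can be enlarged at will by connected sums that leave its boundary untouched. One may still ask whether the interior can be very \emph{small}. The natural language for this question is that of fill-ins.

\begin{defn}
Let $(Y^{n-1},\gamma)$ be a closed Riemannian manifold. A fill-in of $(Y,\gamma)$ is a smooth compact Riemannian manifold $(X^n,g)$ together with an isometry between $\partial X$ and $(Y,\gamma)$. We write $H$ for the mean curvature of $\partial X$ with respect to the outward unit normal $\nu$, so that $H=n-1$ for the Euclidean unit ball.
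\end{defn}

Work on fill-ins has concentrated on upper bounds for $H$. Shi--Tam \cite{ST02} bounded the total mean curvature when $\scal\geq0$ and $Y$ is isometric to a convex Euclidean hypersurface. Gromov \cite{Gro18b} bounded $\min H$ for spin fill-ins in terms of the hyperspherical radius of $Y$. Total mean curvature bounds for more general boundaries are due to Shi--Wang--Wei \cite{SWW22}, B\"ar \cite{Bar26} and Frenck--Hanke--Hirsch \cite{FHH26}. Recently Wang--Wang--Xie--Zhu \cite{WWXZ26} proved scalar--mean curvature comparison theorems without the spin condition.

The note \cite{Gro18b} opens with two model problems. Problem~A$_1$ asks whether large mean curvature rules out fill-ins, and it is the subject of the results just mentioned. Problem~B$_1$, which Gromov attributes to Miao, concerns the interior.

\begin{ques}[Miao, Gromov]\label{ques}
Let $M$ be a continuous function on $(Y,\gamma)$ and let $\sigma\in\R$. Is there a lower bound, in terms of $(Y,\gamma,M)$ and $\sigma$, for the volume of fill-ins with $H=M$ and $\scal\geq\sigma$?
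\end{ques}

\begin{rem}
Some condition on $M$ is necessary. For every $\kappa\geq0$ there are data with $\max M=\kappa$ and $\min M=-\kappa$ that have fill-ins of positive scalar curvature and arbitrarily small volume. See Appendix~\ref{sec:app}.
\end{rem}

The closest results we know require much more of the interior. Miao--Tam \cite{MT11} compare volumes for metrics close to a model metric. There are also sharp reverse isoperimetric inequalities for uniformly convex bodies in space forms of dimension two and three \cite{BD14,DST26}. We are not aware of a published lower bound for general fill-ins. Our first theorem gives one as soon as the threshold in the remark is passed.

\begin{thm}\label{thm:fillin}
Let $(Y^{n-1},\gamma)$ be a closed Riemannian manifold with $n\geq3$, let $\sigma\in\R$, and let $M$ be a continuous function on $Y$ with
\[
\max M+\min M>0.
\]
Then there is $v_0=v_0(Y,\gamma,M,\sigma)>0$ such that every fill-in $X$ with $\scal\geq\sigma$ and $H\geq M$ has $\vol(X)\geq v_0$.
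\end{thm}

In particular, Question~\ref{ques} has an affirmative answer for all $M\geq0$ other than $M\equiv0$, where it can fail. The fill-ins need not be spin or orientable. We deduce Theorem~\ref{thm:fillin} from a local estimate. Write $Q_r=[-r,r]^{n-1}$.

\begin{defn}\label{defn:patch}
A patch is a subset of $\partial X$ with a smooth coordinate map $x$ onto $Q_4$, in which the induced metric $\gamma$ satisfies
\[
\tfrac12g_\euc\leq\gamma\leq2g_\euc,\qquad|\partial\gamma|\leq1,\qquad\scal(\gamma)\geq-1.
\]
\end{defn}

\begin{thm}\label{thm:local}
Let $(X^n,g)$, $n\geq3$, be a smooth Riemannian manifold with boundary. Let $E\subset\partial X$ be a union of $N$ disjoint patches, and suppose that the open unit neighborhood $U$ of $E$ in $X$ has compact closure. Assume that for some $\kappa\geq0$ and $\mu>0$ with $\kappa+\mu\leq1$,
\begin{enumerate}
\item[(i)] $\scal(g)\geq-1$ on $U$;
\item[(ii)] $H\geq-\kappa$ on $U\cap\partial X$;
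\item[(iii)] $H\geq\kappa+\mu$ on $E$.
\end{enumerate}
Then $\vol(U)\geq c(n)\,\mu^{3n}N$ for a constant $c(n)>0$.
\end{thm}

For $N=1$ this says that a lower scalar curvature bound prevents collapse at a strictly mean convex boundary of bounded intrinsic geometry. The linear dependence on $N$ gives a reverse isoperimetric inequality.

\begin{cor}\label{cor:reverse}
Let $(X^n,g)$, $n\geq3$, be compact with $\scal\geq-1$ and $H\geq\mu$, where $0<\mu\leq1$. Suppose that the induced metric on $\partial X$ has $|\mathrm{sec}|\leq1$ and injectivity radius at least $1$. Then
\[
\vol(X)\geq c(n)\,\mu^{3n}\,\mathrm{area}(\partial X).
\]
\end{cor}

We do not claim that the exponent $3n$ is optimal. Appendix~\ref{sec:app} shows only that it cannot be less than $1$. Nor do we determine which individual data with $\max M+\min M\leq0$ admit collapsing fill-ins.

The difficulty is that nothing controls the metric inside $X$. There may be shortcuts between distant boundary points, so that boundary coordinates have no useful Lipschitz extension and the known width inequalities do not apply. We create the missing control by replacing $g$ with graph metrics $g+du^2$, where $u$ solves a capillary problem. A first graph turns small volume into large weighted scalar curvature. Then $n$ further graphs extend coordinates of a patch to Lipschitz functions without decreasing that curvature. This contradicts the width inequality for overtorical bands.

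The interior curvature formula for these graphs goes back to Schoen--Yau's use of the Jang equation \cite{SY81}. Enlarging a metric by graphs while preserving a weighted volume is a main tool in OpenAI's work on Urysohn width \cite{OAI26a,OAI26b}; see also Bi \cite{Bi26}. Jang graphs are applied to fill-ins by Jiang--Wang \cite{JW26}. Our contribution is at the boundary. A contact angle depending on the height prescribes boundary values at a small pointwise cost in mean curvature (Section~\ref{sec:cap}), and a thin collar (Section~\ref{sec:collar}) makes small volume detectable at every point of a patch (Section~\ref{sec:volume}).

\section{Weighted curvature and the width estimate}\label{sec:weighted}

A weighted manifold is a triple $(X,g,f)$ with $f\in C^\infty(X)$. We set $d\m=e^fd\vol$, $d\fa=e^fdA$ and $\dv_fZ=\dv Z+Z(f)$. Its weighted scalar curvature \cite{Per02} and weighted mean curvature are
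\[
\cS=\scal(g)-2\Delta f-|\nabla f|^2,\qquad\cH=H+\partial_\nu f.
\]
The gradient along $\partial X$ is denoted by $D$. For $u\in C^\infty(X)$, put
\[
W=\sqrt{1+|\nabla u|^2},\qquad Z_u=\frac{\nabla u}{W},\qquad\hat g=g+du^2,\qquad\hat f=f-\log W.
\]
We call $(X,\hat g,\hat f)$ the \emph{graph} of $u$, and mark its curvatures with a hat. It has the same measure $\m$ as $(X,g,f)$.

\begin{lma}\label{lma:graph}
Let $p=\dv_fZ_u$, and define $\theta\in(-\frac\pi2,\frac\pi2)$ on $\partial X$ by $\sin\theta=\la Z_u,\nu\ra$. Then
\begin{align}
\hat\cS&\geq\cS+p^2+2\la Z_u,\nabla p\ra,\label{eqn:S}\\
\cos\theta\cdot\hat\cH&=\cH-p\sin\theta-\frac{\la Du,D\theta\ra}{\sqrt{1+|Du|^2}}.\label{eqn:H}
\end{align}
\end{lma}

\begin{proof}
Write $Z=Z_u$ and $\varphi=1/W$. Let $\Sigma=\{s=u(x)\}\subset X\times\R$, with unit normal $\n=(-Z,\varphi)$, second fundamental form $A=\nabla\n$ and mean curvature $H_\Sigma=\mathrm{tr}A$. Then $H_\Sigma+\n(f)=-p$. Vertical translation has normal speed $\varphi$ and horizontal drift $\varphi Z$ along $\Sigma$, and it preserves weighted mean curvature. The variation formula for this curvature therefore gives
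\begin{equation}\label{eqn:jacobi}
-\frac{\Delta_\Sigma\varphi+\la\nabla^\Sigma f,\nabla^\Sigma\varphi\ra}{\varphi}=|A|^2+(\Ric-\nabla^2f)(\n,\n)+\la Z,\nabla p\ra.
\end{equation}
By the Gauss equation and $\Delta f=\Delta_\Sigma f+\nabla^2f(\n,\n)+H_\Sigma\n(f)$, the weighted scalar curvature of $(\hat g,f)$ is
\[
\cS+p^2-|A|^2-2(\Ric-\nabla^2f)(\n,\n).
\]
Replacing $f$ by $f+\log\varphi$ adds $|\nabla^\Sigma\log\varphi|^2$ and twice the left side of \eqref{eqn:jacobi}. This proves \eqref{eqn:S}.

Extend $\nu$ as the unit normal of the hypersurfaces parallel to $\partial X$, and extend $\theta$ by the same formula. Since $\hat g^{-1}=g^{-1}-Z\otimes Z$, the $\hat g$-unit normal of these hypersurfaces is $\hat\nu=\sec\theta\,\nu-\tan\theta\,Z$. The measure is unchanged, so
\[
\hat\cH=\dv_f\hat\nu=\sec\theta\,\cH-\tan\theta\,p-\sec^2\theta\,\la Z-\sin\theta\,\nu,\nabla\theta\ra.
\]
Finally $Z-\sin\theta\,\nu=\cos\theta\,Du/\sqrt{1+|Du|^2}$, which gives \eqref{eqn:H}.
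\end{proof}

Boundary terms like \eqref{eqn:H} are familiar from the Jang equation \cite{WY09} and from stable capillary surfaces \cite{Li20}.

The only global theorem on scalar curvature that we use is the width inequality of Gromov \cite[Section~2]{Gro18a}. In dimensions at least nine his proof relies on Schoen--Yau \cite{SY22}. For recent proofs in all dimensions, see \cite[Theorem~A.4]{Jia26} and the cube inequality in \cite{Bi26}.

\begin{thm}\label{thm:band}
Let $V^k$ be a compact oriented Riemannian manifold with a map of nonzero degree $(V,\partial V)\to(T^{k-1}\times[-1,1],T^{k-1}\times\{\pm1\})$. If $\scal\geq\lambda>0$, then the parts of $\partial V$ lying over $-1$ and over $1$ are at distance at most $2\pi/\sqrt\lambda$.
\end{thm}

The next consequence follows the argument of \cite[Section~3]{Gro18a}. We write $|\cdot|_\infty$ for the maximum norm on $\R^n$.

\begin{lma}\label{lma:cube}
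Let $(X^n,g,f)$ be compact and oriented, and let $F:X\to\R^n$ be $2$-Lipschitz. Suppose that $|F|_\infty\geq L>0$ on $\partial X$ and that $F/|F|:\partial X\to S^{n-1}$ has nonzero degree. Then there is a point at which $|F|_\infty<L$ and $\cS\leq C(n)L^{-2}$.
\end{lma}

\begin{proof}
Embed $T^{n-1}\times[-2,2]$ in $(-\frac12,\frac12)^n$. Fix $b=b(n)\in(0,\frac12)$ so that $T^{n-1}\times[-2,-1]$ and $T^{n-1}\times[1,2]$ are at distance at least $4b$. Choose a smooth map $F'$ with $|F'-F/L|<b$, and $a\in(1,2)$ such that $F'$ is transverse to $T^{n-1}\times\{\pm a\}$.

The preimage of $T^{n-1}\times[-a,a]$ under $F'$ lies in $\{|F|_\infty<L\}$ and maps onto this band with nonzero degree. Let $V$ be a component on which the degree is nonzero. The two parts of $\partial V$ are at distance at least $bL$. On $V\times T^k$, the metric $g+e^{2f/k}g_{\mathrm{flat}}$ has scalar curvature $\cS-|\nabla f|^2/k$. Applying Theorem~\ref{thm:band} and letting $k\to\infty$ gives $\min_V\cS\leq(2\pi/bL)^2$.
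\end{proof}

\section{Capillary graphs with prescribed boundary values}\label{sec:cap}

In this section $(X,g,f)$ is compact. We fix $h\in C^\infty(\R)$ and numbers $a_-<a_+$ such that
\begin{equation}\label{eqn:h}
h'>0,\qquad h(a_-)\leq0\leq h(a_+),
\end{equation}
and we consider the problem
\begin{equation}\label{eqn:cap}
\left\{
\begin{array}{ll}
\dv_fZ_u=h(u)&\text{in }X,\\[1mm]
\la Z_u,\nu\ra=\sin\theta(x,u)&\text{on }\partial X.
\end{array}
\right.
\end{equation}
By \eqref{eqn:S}, the graph of any solution satisfies
\begin{equation}\label{eqn:gain}
\hat\cS\geq\cS+h(u)^2.
\end{equation}

Existence results of the following kind are classical; see Korevaar \cite{Kor88} and Lira--Wanderley \cite{LW13}. We include the gradient estimate, which uses their maximum principle method.

\begin{prop}\label{prop:exist}
Let $\theta(x,s)$ be smooth on $\partial X\times\R$, with $\sup|\theta|<\frac\pi2$, $\partial_s\theta\leq0$ and $\theta(\cdot,a_-)\geq0\geq\theta(\cdot,a_+)$. Then \eqref{eqn:cap} has a smooth solution with $a_-\leq u\leq a_+$.
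\end{prop}

\begin{proof}
We use the continuity method with $t\theta$, $t\in[0,1]$, in place of $\theta$. For $t=0$ the zero of $h$ is a solution. The linearization is invertible because $h'>0$ and $\partial_s\theta\leq0$. Testing with $(u-a_+)_+$ and $(a_--u)_+$ gives $a_-\leq u\leq a_+$. Once $|\nabla u|$ is bounded, the $C^{1,\alpha}$ estimate for conormal problems \cite{Lie88} and Schauder theory give all higher bounds. It remains to bound $W$. Constants in this proof depend on all the data, but not on $t$, which we omit.

Passing to $X\times S^1$ with the metric $g+e^{2f}d\vartheta^2$, we may assume $f=0$. Choose a smooth function $r$ with $|\nabla r|\leq1$ and $\nabla r=\nu$ on $\partial X$. Extend $\theta$ to $X\times\R$ without increasing $\sup|\theta|$. In the notation of Lemma~\ref{lma:graph}, define on $\Sigma$
\[
q=1+\sin\theta\,\la\n,\nabla r\ra,\qquad\Xi=\log(q/\varphi)-\lambda r.
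\]
Note that $C^{-1}\leq q\leq2$.

Let $\eta$ be the outward conormal of $\Sigma$. Along $\partial\Sigma$ we have $q=\cos^2\theta$ and
\[
\nu=\cos\theta\,\eta-\sin\theta\,\n,\qquad\partial_s=\varphi\,\n+\varphi\tan\theta\,\eta+T,
\]
where $T$ is tangent to $\partial\Sigma$ and $T=\partial_s+O(\varphi)$. Differentiating $\la\n,\nu\ra=-\sin\theta$ along $T$ gives $A(T,\eta)=-\partial_s\theta+O(\varphi)\geq-C\varphi$. Hence
\[
\eta(\log\varphi)\geq\tan\theta\,A(\eta,\eta)-C,\qquad\eta(\log q)\leq\tan\theta\,A(\eta,\eta)+C.
\]
Since $\eta(r)=\cos\theta\geq C^{-1}$, we can fix $\lambda$ so that $\eta(\Xi)<0$. Thus $\Xi$ attains its maximum at an interior point.

The function $H_\Sigma=-h(u)$ and its gradient on $\Sigma$ are bounded. The Codazzi equation then gives
\[
\Delta_\Sigma q=-|A|^2(q-1)+O(1+|A|),\qquad|\nabla^\Sigma q|\leq C(1+|A|).
\]
At the maximum point, $\nabla^\Sigma\log\varphi=\nabla^\Sigma\log q-\lambda\nabla^\Sigma r$. Together with \eqref{eqn:jacobi}, this yields
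\[
0\geq\Delta_\Sigma\Xi\geq\frac{|A|^2}{q}+h'(u)(W-1)-C(1+|A|).
\]
So $W\leq C$ at that point, and therefore everywhere.
\end{proof}

We now choose the contact angle so that the boundary values stay near an interval $[\phi_-,\phi_+]$. The point is that the resulting loss of mean curvature does not depend on the geometry of the interior.

\begin{prop}\label{prop:obstacle}
Let $L>0$, and let $\phi_\pm\in C^\infty(\partial X)$ satisfy $a_-\leq\phi_-\leq\phi_+$ and $\phi_-\leq a_+$. Assume that
\begin{enumerate}
\item[(a)] $\cH>h(\phi_--L)$ wherever $\phi_--L\geq a_-$;
\item[(b)] $\cH>-h(\phi_++L)$ wherever $\phi_++L\leq a_+$.
\end{enumerate}
Then there is a smooth $u:X\to[a_-,a_+]$ with $\phi_--L\leq u\leq\phi_++L$ on $\partial X$, whose graph satisfies $\hat\cS\geq\cS$ and
\begin{equation}\label{eqn:loss}
\hat\cH\geq\cH-\max_{[a_-,a_+]}|h|-\frac{\max(|D\phi_-|^2,|D\phi_+|^2)}{2L}
\end{equation}
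at every boundary point where the right side is nonnegative.
\end{prop}

\begin{proof}
We first construct barriers, as in Serrin's work \cite{Ser69}. On a fixed small collar of $\partial X$, let $\rho$ be the distance to $\partial X$, extend $\phi_\pm$ constantly along normal geodesics, and put
\[
u_-=\phi_--L-\lambda\rho,\qquad u_+=\phi_++L+\lambda\rho.
\]
As $\lambda\to\infty$, we have $Z_{u_\pm}\to\pm\nabla\rho$ in $C^1$, and $\dv_f(-\nabla\rho)=\cH$ on $\partial X$. The set $\{u_-\geq a_-\}$ lies within distance $O(1/\lambda)$ of $\partial X$, over the compact set on which (a) is assumed. The same holds for $\{u_+\leq a_+\}$ and (b). So we can fix $\lambda$ such that these two sets miss the inner edge of the collar, and
\begin{equation}\label{eqn:barrier}
\dv_fZ_{u_-}>h(u_-)\ \text{ on }\{u_-\geq a_-\},\qquad\dv_fZ_{u_+}<h(u_+)\ \text{ on }\{u_+\leq a_+\}.
\end{equation}

Choose $\theta_*\in(0,\frac\pi2)$ with $\sin\theta_*>\lambda/\sqrt{1+\lambda^2}$. Let $\Theta$ be smooth, with $\Theta=0$ on $(-\infty,0]$, $\Theta=\theta_*$ on $[1,\infty)$ and $0\leq\Theta'\leq2$. Set
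\[
\theta(x,s)=\Theta\Big(\frac{\phi_-(x)-s}{L}\Big)-\Theta\Big(\frac{s-\phi_+(x)}{L}\Big).
\]
At each point at most one of the two arguments is positive. Proposition~\ref{prop:exist} gives a solution $u$ of \eqref{eqn:cap}, and $\hat\cS\geq\cS$ by \eqref{eqn:gain}.

Suppose that $u_--u$ has a positive maximum on the collar. At that point $u_->a_-$. If the point is interior, then $\dv_fZ_{u_-}\leq h(u)<h(u_-)$, contrary to \eqref{eqn:barrier}. If it lies on $\partial X$, then $Du=Du_-$ and $\partial_\nu u\leq\partial_\nu u_-=\lambda$, so $\la Z_u,\nu\ra<\sin\theta_*$. But $u<\phi_--L$ forces $\theta=\theta_*$. Hence $u\geq u_-$, and in the same way $u\leq u_+$.

Finally, for one choice of sign and some value $\Theta'\in[0,2]$,
\[
-\la Du,D[\theta(x,u)]\ra=\frac{\Theta'}{L}\big(|Du|^2-\la Du,D\phi_\pm\ra\big)\geq-\frac{|D\phi_\pm|^2}{2L}.
\]
Now \eqref{eqn:loss} follows from \eqref{eqn:H}.
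\end{proof}

\section{Choice of the collar}\label{sec:collar}

From now on we assume the hypotheses of Theorem~\ref{thm:local}. Passing to the orientation double cover doubles both $N$ and $\vol(U)$, so we may assume that $X$ is oriented. Let $E_1,\dots,E_N$ be the patches, and let $d$ be the distance from $E$ in $X$.

By rounding corners, we choose a compact domain $X_0\subset U$ with smooth boundary $Y$ that contains a neighborhood in $X$ of $\{d\leq\frac12\}$. Put $\Gamma=Y\cap\{d\leq\frac12\}$. Then $E\subset\Gamma\subset\partial X$. Fix a cutoff $\chi_0:Q_4\to[0,1]$, depending only on $n$, which equals $1$ on $Q_3$ and is supported in the interior of $Q_4$. We regard it also as a function on $Y$, equal to $\chi_0(x)$ on each patch and to zero elsewhere.

The manifold $X_0$ need not contain a collar of controlled geometry, so we attach one from outside. The interpolation is in the spirit of Miao's smoothing of corners \cite{Mia02}.

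\begin{lma}\label{lma:collar}
There is $c_0(n)>0$ such that the following holds for $0<\delta\leq c_0\mu$. There are a compact oriented weighted manifold $(X',g',f)$ extending $(X_0,g)$, and a $2$-Lipschitz retraction $\pr:X'\to X_0$ that identifies $\partial X'$ diffeomorphically with $Y$, such that
\begin{enumerate}
\item[(i)] $\cS\geq-3$ and $|f|\leq1$;
\item[(ii)] $\cH\geq\kappa+\frac78\mu$ on $E$, and $\cH\geq-\kappa-\frac18\mu$ on $\Gamma$;
\item[(iii)] $X'$ contains disjoint regions
\[
\mathcal C_j=\{(x,t):x\in Q_4,\ 0\leq t\leq\delta\chi_0(x)\},\qquad j=1,\dots,N,
\]
with $E_j=\{t=\delta\chi_0\}\subset\partial X'$, on which $g'=dt^2+\gamma'$ for a metric $\gamma'$ independent of $t$ with $\frac13g_\euc\leq\gamma'\leq3g_\euc$;
\item[(iv)] $\m(X'\setminus\bigcup_j\mathcal C_j)\leq2\vol(U)$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $H$ now denote the mean curvature of $Y$ in $X_0$. Interpolating between a constant and $H-\frac1{16}\mu$, choose a smooth function $m<H$ on $Y$ with $m=\kappa+\frac{15}{16}\mu$ on $E$ and $m\geq-\kappa-\frac1{16}\mu$ on $\Gamma$. Extend $g$ slightly across $Y$ and write it as $dt^2+g_t$, with $t>0$ outside $X_0$ and $g_0=\gamma$.

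Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Let $B$ be a large constant and let $\e>0$ be small. Choose a smooth convex function $\Psi(t)$ which vanishes for $t\leq-\e$, with $\Psi''=B$ on $[0,\e]$ and $0\leq\Psi'\leq3B\e$. Define
\[
\tilde g_t=\gamma+\int_0^t\chi(s/\e)\,\partial_sg_s\,ds,\qquad f=m\int_0^t\big(1-\chi(s/\e)\big)\,ds-\Psi(t).
\]
Put $X'=X_0\cup\{0\leq t\leq\e+\delta\chi_0\}$, with $g'=dt^2+\tilde g_t$ near $Y$ and on the added part. Let $\pr$ be the projection to $Y$ on the added part. For $t\geq\e$ the metric $\tilde g_t=\gamma'$ is independent of $t$, and $\gamma'\to\gamma$ smoothly as $\e\to0$.

On $X_0$ we have $\cS\geq-1-O(\e)$, because $\Psi''\geq0$. For $0\leq t\leq\e$,
\begin{align*}
\cS&=-\mathrm{tr}_{\tilde g_t}\partial_t^2\tilde g_t-2\partial_t^2f+O(1)\\
&=-\e^{-1}\chi'(t/\e)\big(\mathrm{tr}_{\tilde g_t}\partial_tg_t-2m\big)+2B+O(1).
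\end{align*}
Here $O(1)$ is bounded independently of $B$ and $\e$ as long as $3B\e\leq1$. The bracket tends to $2(H-m)>0$ as $\e\to0$. So $\cS\geq0$ on this layer if we first take $B$ large and then $\e$ small. The remaining part $\{t>\e\}$ lies over $E$, where $m$ is a constant in $(0,1)$. There
\[
\cS=\scal(\gamma')+2\Psi''-(m-\Psi')^2\geq-2-o(1).
\]

The boundary of $X'$ is the graph $t=\e+\delta\chi_0$ in a product metric. By Definition~\ref{defn:patch}, $|\cH-m|\leq C(n)\delta+O(\e)$. This gives (ii) if $c_0$ and $\e$ are small. The other assertions hold for small $\e$, after replacing $t$ by $t-\e$ in (iii).
\end{proof}

\section{The volume estimate}\label{sec:volume}

In this section $C$ and $c$ denote positive constants depending only on $n$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We will choose a small constant $c_1(n)$ and then a large constant $C_1(n)\geq1$. Set
\begin{equation}\label{eqn:constants}
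L=c_1\mu,\qquad K=\frac{C_1}{\mu},\qquad z=\frac{\mu}{64K},\qquad\delta=\frac{z}{32K}=\frac{\mu^3}{2048\,C_1^2}.
\end{equation}
For large $C_1$, Lemma~\ref{lma:collar} applies with this $\delta$ and gives $(X',g',f)$. Write $\mathcal V=\vol(U)$, and fix $\tau\in(0,1]$ with $\tau\,\m(X')\leq K^2\mathcal V$.

Let $\theta(s)$ be smooth and nonincreasing, with values in $[0,\frac\pi2)$, such that $\sin\theta=z$ for $\tau s\leq3K$ and $\theta=0$ for $\tau s\geq4K$. Proposition~\ref{prop:exist}, with $h(s)=\tau s$, $a_-=0$ and $a_+=4K/\tau$, gives a function $v$ on $X'$ such that
\begin{equation}\label{eqn:v}
p:=\dv_fZ_v=\tau v\in[0,4K],\qquad\la Z_v,\nu\ra=\sin\theta(v)\in[0,z].
\end{equation}
The idea is that small volume forces $p$ to be large along a patch, while the scalar curvature bound forbids this. We begin with the second statement.

\begin{claim}\label{claim:small}
In every patch $E_j$ there is a point of $Q_1$ at which $p\leq2K$.
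\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:small}]
Suppose that $p>2K$ on $Q_1\subset E_j$. Below, $Q_r$ and $x_i$ refer to this patch. We replace $(X',g',f)$ by a graph $n+1$ times. Each step enlarges the metric, so upper bounds for gradients of fixed functions persist.

First take the graph of $v$. By \eqref{eqn:gain}, it satisfies
\begin{equation}\label{eqn:Sp}
\cS\geq p^2-3.
\end{equation}
In \eqref{eqn:H} we have $\la Dv,D\theta\ra\leq0$, $p\sin\theta\leq\frac1{16}\mu$ and $1\leq\sec\theta\leq1+z^2$. Since $\kappa+\mu\leq1$ and $z^2<\frac1{16}\mu$, Lemma~\ref{lma:collar}(ii) shows that on this graph
\begin{equation}\label{eqn:H1}
\cH\geq\kappa+\tfrac34\mu\ \text{ on }E,\qquad\cH>-\kappa-\tfrac14\mu\ \text{ on }\Gamma.
\end{equation}

Next we separate the center of the patch from the rest of the boundary. Choose a smooth $\phi:Y\to[-3L,2L]$ with $\phi=2L$ on $Q_1$, $\phi=-3L$ outside $Q_2$ and $|D\phi|\leq CL$. Choose a smooth $\chi_1:Y\to[0,1]$ which vanishes on $\{d\leq\frac14\}$ and equals $1$ outside $\Gamma$. We apply Proposition~\ref{prop:obstacle} with
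\[
\phi_-=\phi,\qquad\phi_+=\phi+L+4L\chi_1,\qquad a_-=-3L,\qquad a_+=2L,
\]
and with a function $h$ such that $h'>0$ and
\[
h(-3L)=0,\qquad h(-L)=\kappa+\tfrac14\mu,\qquad h(2L)=\kappa+\tfrac12\mu.
\]
Condition (a) concerns only points of $Q_2$. Condition (b) concerns only points of $\Gamma$, and $\phi_++L\geq-L$ there. So both follow from \eqref{eqn:H1}. We obtain a function $u_n\leq2L$ with
\begin{equation}\label{eqn:un}
u_n\geq L\ \text{ on }Q_1,\qquad u_n\leq-L\ \text{ on }(Y\setminus Q_2)\cap\{d\leq\tfrac14\}.
\end{equation}
Pass to its graph. By \eqref{eqn:loss}, now $\cH\geq\frac14\mu-CL$ on $E_j$, provided $c_1$ is small.

We then treat the tangential coordinates. Let $\chi_2:Y\to[0,1]$ be a fixed cutoff, equal to $1$ on $Q_2$ and supported in $Q_3$. For $i=1,\dots,n-1$ in turn, apply Proposition~\ref{prop:obstacle} with
\[
\phi_\pm=2Lx_i\chi_2\pm6L(1-\chi_2),\qquad a_\pm=\pm6L,\qquad h(s)=s,
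\]
and pass to the graph of the resulting function $u_i$. Conditions (a) and (b) concern only points of $Q_3$, and they hold if $\cH>6L$ there. Each step lowers the bound for $\cH$ on $E_j$ by at most $CL$. We fix $c_1\leq\frac1{50}$ so small that $\cH\geq\frac18\mu>6L$ on $E_j$ throughout. Thus all the steps can be carried out, and
\begin{equation}\label{eqn:ui}
|u_i-2Lx_i|\leq L\quad\text{on }Q_2,\qquad i=1,\dots,n-1.
\end{equation}

The final metric is $g_*=g'+dv^2+\sum_{i=1}^ndu_i^2$, and \eqref{eqn:Sp} still holds for it with the final weight. Define
\[
\xi=(2-p/K)_++4\,d\circ\pr,\qquad F=(u_1,\dots,u_{n-1},\,u_n-3L\xi).
\]
With respect to $g_*$, the function $\xi$ is $9$-Lipschitz, so $F$ is $2$-Lipschitz. By assumption $\xi=0$ on $Q_1$. Wherever $\xi\geq1$ we have $F_n\leq-L$. Hence \eqref{eqn:un} and \eqref{eqn:ui} give:
\begin{enumerate}
\item[(1)] $F_n\geq L$ on $Q_1$;
\item[(2)] $F_n\leq-L$ on $Y\setminus Q_2$;
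\item[(3)] at each point of $Q_2\setminus Q_1$, there is $i<n$ with $|F_i|\geq L$ and $x_iF_i>0$.
\end{enumerate}
In particular $|F|_\infty\geq L$ on $Y$.

Compare $F|_Y$ with $G=(\chi_2x_1,\dots,\chi_2x_{n-1},\phi)$. By (1)--(3), at each point of $Y$ some coordinate of $F$ and the same coordinate of $G$ are nonzero and have the same sign. So the linear homotopy from $F|_Y$ to $G$ avoids the origin. The map $G/|G|$ takes the value $(0,\dots,0,1)$ only at $x=0$, which is a regular point. Its degree is therefore $\pm1$.

Lemma~\ref{lma:cube} now gives a point with $|F|_\infty<L$ and $\cS\leq CL^{-2}$. At this point $\xi<1$, so $p>K$, and \eqref{eqn:Sp} yields $K^2-3\leq CL^{-2}$. By \eqref{eqn:constants}, this is impossible if $C_1$ is large.
\end{proof}

For the rest of the proof we work in $(X',g',f)$. Put
\[
\psi=(3K-p)_+,\qquad I=\sum_{j=1}^N\int_{\mathcal C_j}\psi\,d\m.
\]

\begin{claim}\label{claim:upper}
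We have $I\leq19K\mathcal V$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:upper}]
On $\{\psi>0\}$ we have $p\leq3K$, $\sin\theta(v)=z$ and
\[
-\la Z_v,\nabla\psi\ra=\frac{\tau|\nabla v|^2}{\sqrt{1+|\nabla v|^2}}\geq|\nabla\psi|-\tau.
\]
Multiply \eqref{eqn:v} by $\psi$ and integrate by parts. Lemma~\ref{lma:collar}(iv) and the choice of $\tau$ give
\begin{equation}\label{eqn:energy}
z\int_Y\psi\,d\fa+\int_{X'}|\nabla\psi|\,d\m\leq3K\int_{X'}\psi\,d\m+\tau\,\m(X')\leq3KI+19K^2\mathcal V.
\end{equation}
Integrating along the $t$-segments of the collars and using $|f|\leq1$, we also find
\[
I\leq8\delta\Big(\int_Y\psi\,d\fa+\int_{X'}|\nabla\psi|\,d\m\Big).
\]
Since $z\leq1$, the left side of \eqref{eqn:energy} is at least $zI/8\delta=4KI$. The claim follows.
\end{proof}

In the other direction, one point with $p\leq2K$ already contributes a definite amount to $I$. This is a density estimate of De Giorgi type.

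\begin{claim}\label{claim:lower}
For each $j$, we have $\int_{\mathcal C_j}\psi\,d\m\geq cK\delta^n$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:lower}]
Let $y\in Q_1\subset E_j$ be the point from Claim~\ref{claim:small}. We use the coordinates $(x,t,s)$ on $Q_3\times[0,\delta]\times\R\subset X'\times\R$. In them, the product metric and the weighted measures are uniformly equivalent to the Euclidean ones. For $0<r\leq\delta$, let $B_r$ be the Euclidean half-ball in $\{t\leq\delta\}$ with center $(y,v(y)+\delta)$ and radius $r$. Set
\[
\Omega=\{s>v\},\qquad\omega(r)=|\Omega\cap B_r|.
\]
The center lies in $\Omega$, so $\omega(r)>0$.

The unit vector field $(Z_v,-(1+|\nabla v|^2)^{-1/2})$, extended independently of $s$, is the outward normal of $\Omega$ along $\{s=v\}$. By \eqref{eqn:v}, its weighted divergence is at most $4K$, and its outward normal component on $\{t=\delta\}$ is nonnegative. The divergence theorem on $\Omega\cap B_r$ thus gives, for almost every $r$,
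\[
\mathrm{area}(\{s=v\}\cap B_r)\leq C\big(K\omega(r)+\omega'(r)\big).
\]
The spherical part of $\partial(\Omega\cap B_r)$ has area $\omega'(r)$. So the relative isoperimetric inequality in a half-space implies
\[
\omega^{\frac n{n+1}}\leq C(K\omega+\omega')\leq CK\delta\,\omega^{\frac n{n+1}}+C\omega'.
\]
Since $K\delta\leq1/C_1$, the first term on the right can be absorbed if $C_1$ is large. This is our last requirement on $C_1$. Integration gives $\omega(\delta)\geq c\delta^{n+1}$.

The projection of $\Omega\cap B_\delta$ to $\mathcal C_j$ therefore has measure at least $c\delta^n$. On this projection $v<v(y)+2\delta$, so $p\leq2K+2\delta\leq\frac52K$ and $\psi\geq\frac12K$.
\end{proof}

Claims~\ref{claim:upper} and~\ref{claim:lower} give $\mathcal V\geq cN\delta^n$. By \eqref{eqn:constants}, this is the asserted bound.
\end{proof}

The two global statements follow by scaling.

\begin{proof}[Proof of Theorem~\ref{thm:fillin}]
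Let $\kappa_0=\max(0,-\min M)$. The hypothesis says that $2\mu_0:=\max M-\kappa_0$ is positive. For small $r>0$, normal coordinates for $r^{-2}\gamma$ at a maximum point of $M$ define a patch on which $M\geq\kappa_0+\mu_0$. Fix such an $r$ with $r^2\sigma\geq-1$ and $r(\kappa_0+\mu_0)\leq1$. It depends only on $(Y,\gamma,M,\sigma)$. Theorem~\ref{thm:local} applies to $(X,r^{-2}g)$ with $N=1$, $\kappa=r\kappa_0$ and $\mu=r\mu_0$. It gives $\vol(X)\geq c\,r^n(r\mu_0)^{3n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reverse}]
By the $C^1$ bounds for the metric in harmonic coordinates \cite{JK82}, there is $r=r(n)\in(0,1)$ such that every boundary point is the center of a patch for $r^{-2}g$. In that metric, a patch lies within intrinsic distance less than $6\sqrt n$ of its center. So a maximal $12\sqrt n$-separated subset of $\partial X$ gives $N$ disjoint patches. Volume comparison on $\partial X$ shows that $N\geq c\,\mathrm{area}(\partial X)$. Now apply Theorem~\ref{thm:local} with $\kappa=0$ and with $r\mu$ in place of $\mu$.
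\end{proof}

\appendix

\section{Fill-ins of small volume}\label{sec:app}

We give two elementary families of examples in each dimension $n\geq3$. Let $g_S$ be the round metric on $S^{n-1}\subset\R^n$.

The first family shows that the condition $\max M+\min M>0$ in Theorem~\ref{thm:fillin} cannot be weakened to $\max M+\min M\geq0$. For $a\geq0$, let $\Phi_t$ be the flow on $S^{n-1}$ of the vector field $-a\nabla x_1$, whose divergence is $a(n-1)x_1$. Consider
\[
X_\e=[0,\e]\times S^{n-1},\qquad g=dt^2+\Phi_t^*g_S,\qquad0<\e\leq1.
\]
As $a\to0$, the scalar curvature tends uniformly to $(n-1)(n-2)$. So it is positive for small $a$. The map $\Phi_t$ identifies each slice isometrically with the unit sphere, and under this identification its mean curvature with respect to $\partial_t$ is $a(n-1)x_1$. Hence all $X_\e$ are fill-ins of the same data: two unit spheres, with $M=a(n-1)x_1$ on one and $M=-a(n-1)x_1$ on the other. We have $\max M=-\min M=a(n-1)$, while $\vol(X_\e)\to0$. Rescaling gives any prescribed value of $\max M$.

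The second family concerns the dependence on $\mu$. For $0<\mu\leq1$, define $r_0$ by $r_0^{n-2}=1-\mu^2/(n-1)^2$. Take the region $\{r\leq1\}$, on both sides of the horizon, in the doubled Schwarzschild manifold
\[
g=\frac{dr^2}{1-(r_0/r)^{n-2}}+r^2g_S,\qquad r\geq r_0.
\]
Reflection across the horizon composed with the antipodal map is a free isometric involution. The quotient is a scalar-flat fill-in of the unit sphere with $H\equiv\mu$. Its volume is at most
\[
C(n)\int_{r_0}^1\frac{dr}{\sqrt{1-(r_0/r)^{n-2}}}\leq C(n)\sqrt{1-r_0}\leq C(n)\,\mu.
\]
Thus the exponent of $\mu$ in Theorem~\ref{thm:local} and Corollary~\ref{cor:reverse} cannot be less than $1$.

\end{document}
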